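# Density of hyperbolicity and combinatorial rigidity in the real tangent family

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that hyperbolic maps are dense in the family $it\tan z$, $t\in\mathbb R$, and that a non-periodic kneading sequence determines the parameter. No assumption is made on the recurrence of the asymptotic values or on the combinatorics of renormalization.

## 1. Introduction

Let $T_t(z)=it\tan z$. This map interchanges the real and imaginary axes, and its only singular values are the asymptotic values $\pm t$. It is *hyperbolic* if it has an attracting cycle. Since $T_{-t}=-T_t$, we take $t>0$. The real dynamics is that of
$$f_t(x)=-T_t^2(x)=t\tanh(t\tan x).$$
This odd map sends each interval $(k\pi-\frac\pi2,k\pi+\frac\pi2)$ increasingly onto $(-t,t)$, and is infinitely flat at the *poles* $\frac\pi2+\pi\mathbb Z$.

A point whose orbit meets a pole is a *prepole*. The *itinerary* of any other real $x$ is the sequence of integers nearest to $f_t^n(x)/\pi$, $n\ge0$. If $t$ is a prepole of $f_t$, the parameter $t$ is a *virtual centre*. Otherwise the itinerary of $t$ is the *kneading sequence* $\kappa(t)$. Throughout, "periodic" means purely periodic.

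**Theorem A.** *If $t,\tilde t>\pi/2$ have the same non-periodic kneading sequence, then $t=\tilde t$.*

**Theorem B.** *The set of $t$ for which $T_t$ is hyperbolic is open and dense in $\mathbb R$.*

The maps $\lambda\tan z$ with $\lambda$ real and $|\lambda|\neq0,1$ are known to be hyperbolic [DK]. So every stable component of the complex tangent family that meets either axis is hyperbolic. Also, the infinitely renormalizable parameter $t_\infty$ of [CJK1] is the only parameter with its kneading sequence, and it is a limit of hyperbolic parameters from both sides. We make no claim about density in the whole $\lambda$-plane.

### Previous results

Density of hyperbolicity was proved for real quadratic polynomials by Graczyk–Świątek [GS] and Lyubich [L], and for real polynomials by Kozlovski–Shen–van Strien [KSS]. Rempe-Gillen and van Strien [RvS] extended it to large classes of real entire maps and circle maps. In these results the real critical points have finite order. The same is assumed in the general quasisymmetric rigidity theorem of Clark–van Strien [CvS].

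Keen and Kotus [KK] described the hyperbolic components of the tangent family. Chen, Jiang and Keen [CJK1] constructed one cascade of them, converging to $t_\infty$, and proved transversality at virtual centres; see also [CJK2]. Levin–Shen–van Strien [LSS] proved transversality and monotonicity for certain families with flat critical points. These results do not exclude an interval of non-hyperbolic parameters with constant kneading sequence. Related work includes the approximation of non-recurrent exponential maps by hyperbolic ones [AC] and the theory of tangent-like maps [ABF].

To our knowledge, Theorems A and B are the first results of their kind that allow arbitrary recurrence to a flat singularity.

### Method

We follow Sullivan's scheme: maps with the same combinatorics are shown to be quasiconformally conjugate. We use pseudo-conjugacies that are kept simple on a central region, as in [AKLS], and the spreading principle and last children, as in [KSS].

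Here the maps between puzzle pieces are coverings of infinite degree, so estimates that depend on the degree are unavailable. (See [LŚ] for how the geometry degenerates at infinite criticality.) We replace them by a self-improving inequality. Along a suitable nest of pieces, the dilatation $K$ needed at one level and the dilatation $K'$ needed four levels deeper satisfy $\log K\le C(\log\log K')^2$ when $K'$ is large (§§5–6). If the dilatations are unbounded, the pieces must therefore shrink extremely fast. In that case two real estimates (§7) give the same inequality with $K'=K$, which bounds $K$.

### Conventions

Constants $C,c>0$ may depend on the fixed parameters, but not on puzzle depths. Quasiconformal (qc) maps are *symmetric*, meaning that they commute with conjugation and increase on $\mathbb R$. The one exception is the deformation in §4, Step 4.

We use standard qc theory [BF], in particular the following two facts.

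* *Gluing.* Suppose a qc map is replaced, on disjoint Jordan domains, by uniformly qc maps with the same boundary values. Then the result is qc.
* *Hersch–Pfluger.* A $K$-qc map $\phi$ of the unit disc into itself with $\phi(0)=0$ satisfies $|\phi(z)|\le4|z|^{1/K}$.

## 2. The real map

We use the following facts from [DK, KK]. The map $T_t$ has no wandering or Baker domains. Each attracting or parabolic cycle attracts an asymptotic value. The boundary of a rotation domain lies in the closure of the singular orbits.

For $t>1$ the Schwarzian derivative $2(1-t^2\sec^4x)$ of $f=f_t$ is negative. So the derivative of an iterate has no interior local minimum (the *minimum principle*), and iterates expand cross-ratios [MvS].

We say that $f^j$ is *continuous* on an interval if it is defined at every point of it. We often use this observation:

**(P)** If $f^j$, $j\ge1$, is continuous on an interval $J\ni t$ and maps $J$ into $J$ or into $-J$, then $\kappa(t)$ is periodic.

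**Lemma 2.1.**

(a) *A virtual centre $t_0\ge\pi/2$ has a punctured real neighbourhood consisting of hyperbolic parameters with periodic kneading sequence.*

(b) *Let $t>\pi/2$ not be a virtual centre. If $\kappa(t)$ is periodic, then $T_t$ has an attracting or parabolic cycle. Otherwise its Julia set is the sphere.*

(c) *Only countably many $T_t$ have a parabolic cycle.*

*Proof.* (a) Let $f_{t_0}^n(t_0)$ be the pole $c_0$. By induction, $t\mapsto f_t^n(t)$ is holomorphic outside a countable closed subset of $\mathbb C$, and non-constant near $0$. Hence $\varepsilon=|f_t^n(t)-c_0|$ is small and positive for $t\ne t_0$ near $t_0$.

For a small fixed $c$, the image of $J=[t-c\varepsilon,t]$ under $f_t^n$ lies at distance between $\varepsilon/2$ and $2\varepsilon$ from $c_0$. There both $t-|f_t|$ and $f_t'$ are $O(e^{-1/\varepsilon})$. So one of $\pm f_t^{n+1}$ contracts $J$ into itself.

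(b) If $\kappa(t)$ has period $p$, then $f^{jp}(t)$ decreases to a limit $x$. If $x$ were a prepole, then $f^{jp+i}(t)\to-t$ for some $i$. This would give $f^p(-t)=-t$, although $-t$ is an omitted value. So $f^p(x)=x$ and $0<(f^p)'(x)\le1$.

Conversely, suppose the Fatou set is not empty. A rotation domain would have its boundary in the axes, so it would contain a quadrant, where $T_t$ is not injective. Hence there is an attracting or parabolic cycle, and it lies in the axes. Thus $f^p(x)=x$ and $(f^p)'(x)\le1$ for some real $x$.

The points with the itinerary of $x$ form an interval $I$, non-degenerate by the minimum principle. An endpoint of $I$ that is not a prepole is fixed by $f^p$, with derivative at least $1$. If both endpoints were of this kind, then $(f^p)'>1$ inside $I$, which is impossible. So some image of $I$ has $t$ or $-t$ as an endpoint, and $\kappa(t)$ is periodic.

(c) Let $P_p$ be the set of $t$ for which $f_t^p$ has a real fixed point of multiplier $1$. Suppose $P_p$ accumulates at $t_0>0$. The corresponding cycles stay away from the poles, so they have a limit cycle. Near it, the analytic set $\{f_t^p(z)=z,\ (f_t^p)'(z)=1\}$ contains a curve that projects onto a neighbourhood of $t_0$.

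For real $t$, parabolic cycles lie in the axes. So $P_p$ contains a real neighbourhood of $t_0$. The accumulation set of $P_p$ is therefore open and closed in $(0,\infty)$. It misses $(0,1)$, where $0$ attracts both asymptotic values, so it is empty. ∎

**From now on, $t,\tilde t>\pi/2$ have the same non-periodic kneading sequence**, with first symbol $k_0$. Tildes denote objects belonging to $\tilde t$.

The minimum principle gives $f(x)>x$ on $(0,\pi/2)$, so only $0$ has itinerary $000\ldots$. Hence $\kappa(t)$ determines the position of each $f^n(t)$ relative to $\frac\pi2\mathbb Z$. Except in §4, we assume that the orbit of $t$ does not land on $0$.

## 3. Puzzle pieces and pseudo-conjugacies

### The box mapping

Put $v=t$. For large $R$ define
$$V=\{\operatorname{Re}z>\tfrac\pi2,\ |z|<R\},\qquad U_1=\{0<\operatorname{Re}z<\tfrac\pi2,\ f(z)\in V\}.$$
The coordinate $\zeta=t\tan z$ maps the strip $0<\operatorname{Re}z<\pi/2$ onto the right half-plane, and $f=t\tanh\zeta$. So $U_1$ is a Jordan domain of height $O(\log R)$, touching the boundary of the strip only at $\pi/2$. The map $f:U_1\to V\setminus\{v\}$ is a universal covering.

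The inverse branch $\phi(z)=\arctan(t^{-1}\operatorname{artanh}(z/t))$ maps $\{|\operatorname{Re}z|\le\pi/2\}$ univalently to a relatively compact subset of its interior. Put $U_{j+1}=\phi(U_j)$. For large $R$ the domains
$$W=k\pi\pm U_j\qquad(1\le k\le k_0,\ j\ge1)$$
are disjoint and lie in $V$. Define $F(k\pi\pm z)=f^j(z)$ for $z\in U_j$. Each $F:W\to V\setminus\{v\}$ is a universal covering. On the real line, $F$ is the first return map of $|f|$ to $V$. So all the points $v_i=F^i(v)$ are defined, and $v_i<v$ for $i\ge1$.

**Lemma 3.1.** *There is a qc map $H_0$ of $\mathbb C$, equal to the identity near $\infty$, with $H_0(0)=0$, $H_0(V)=V$ and $H_0(v)=\tilde v$. It sends each $U_j$ and each $W$ to the corresponding domain for $\tilde t$, and respects the dynamics on their boundaries.*

*Proof.* The domains are defined, with the same $R$, for all parameters between $t$ and $\tilde t$. By compactness it suffices to compare one such parameter, again called $t$, with nearby parameters $s$.

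For complex $s$ near $t$, move $v$ to $s$. Move $\partial V$ near $\pi/2$ by $z\mapsto z_s$, where $s\tan z_s=t\tan z$, and multiply the displacement by a fixed smooth cutoff. For real $s$ this preserves $\partial V$. Lift the motion to $\partial U_1$, transport it to $\partial U_j$ by $\phi_s^{j-1}$, and transport it to $\partial W$ by $z\mapsto k\pi\pm z$. Fix $0$ and a neighbourhood of $\infty$.

We check injectivity. In the coordinate $s\tan z$ at a pole, the two adjacent domains $\pm U_1+\pi\mathbb Z$ are bounded by $\pi i$-periodic curves in the open right and left half-planes. At $\pi/2$, the curve $\partial V$ is the imaginary axis. So no collision occurs at a pole.

Apart from these contacts and the contact of $U_1$ with $U_2$ at $\phi(\pi/2)$, the curves $\partial V$ and $\partial U_1$ are at positive distance from the union of the others. That last contact, and all remaining pairs, are reduced to the preceding cases by the injectivity of $\phi_s$.

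We thus have a holomorphic motion. Its Bers–Royden extension [BR] is qc, and is symmetric for real $s$. ∎

### Pieces and children

A *piece of depth $n$* is a component of $F^{-n}(V)$. It is a Jordan domain. Write $Y^n(z)$ for the piece containing $z$, and $V^n=Y^n(v)$. If a piece of depth $n$ meets $\mathbb R$, it does so in an interval on which $F^n$ is monotone. This interval consists of the real points that visit the same first $n$ domains $W$.

Let $w=w_0w_1\ldots$ record the domains containing $v_0,v_1,\ldots$. This word is the same for both maps, and it is not periodic. Let $m(r)$ be the length of the common prefix of $w$ and $w_rw_{r+1}\ldots$. Thus $v_r\in V^n$ if and only if $m(r)\ge n$. Call $w$ *recurrent* if $\sup_{r\ge1}m(r)=\infty$.

We call $N=n+p$ a *child* of $n$ if $p$ is the least period of the prefix $w[0,N)$. In that case:

* for $0<i<p$, the map $F^i$ sends $V^N$ conformally onto a piece not containing $v$;
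* $F^p:V^N\to V^n\setminus\{v\}$ is a universal covering.

If $m(r)\ge n$, then $n+r$ is a descendant of $n$. The intermediate generations correspond to the integers $s\in(0,r)$ with $s+m(s)\ge n+r$.

### Pseudo-conjugacies

Let $H$ be a qc map that agrees with $H_0$ outside $\bigcup W$ and sends $v$ to $\tilde v$. Its *lift* equals $H_0$ outside $\bigcup W$, and on each $W$ it is the symmetric solution $H'$ of $\tilde F\circ H'=H\circ F$.

Define $H_{n+1}$ as the lift of $H_n$, corrected on a compact subset of $V^{n+1}$ so that it sends $v$ to $\tilde v$. Lifting isotopies shows inductively that $H_{n+1}=H_n$ outside the pieces of depth $n+1$.

Let $K_*$ be the dilatation of $H_0$. Let $K_N$ be the least $K\ge K_*$ for which there is a $K$-qc map $(V^N,v)\to(\tilde V^N,\tilde v)$ with the boundary values of $H_N$. The main estimate, proved in §§5–8, is the following.

**Proposition 3.2.** *If $w$ is recurrent, then $\sup_NK_N<\infty$.*

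Let $X$ be the set of points with infinite $F$-orbit. Let $X_N\subset X$ consist of those whose orbit avoids $V^N$.

**Lemma 3.3.** *The set $X$ is nowhere dense, and $X_N$ has area zero. Two real points of $X_N$ that visit the same sequence of domains coincide.*

*Proof.* The Julia set is the sphere. So every disc contains an open set on which some iterate of $f$ has modulus greater than $R$. Such a set misses $X$.

Let $z\in X_N$. Since $X$ has no interior, hyperbolic balls of fixed radius about $z$ in $Y^n(z)$ shrink to $z$. The map $F^n:Y^n(z)\to V$ is a composition of conformal isomorphisms and at most $N$ coverings of domains $V^m\setminus\{v\}$ with $m<N$. The orbit of $z$ stays outside $V^N$. So the hyperbolic derivative of $F^n$ at $z$ is bounded below, uniformly in $n$ and $z$. Consequently $F^n$ is univalent, with bounded distortion, on a hyperbolic ball of definite radius.

Next, every hyperbolic ball of $V$ of fixed radius centred in $X_N$ contains a ball of definite radius missing $X$. Away from $\pi/2$ this follows from compactness. Near $\pi/2$, use the coordinate $\zeta=-t\tan z$. There $X$ lies in a nowhere dense $\pi i$-periodic set, and $X_N$ lies in a strip $c\le\operatorname{Re}\zeta\le C$, so compactness applies again. Pulling these balls back shows that $X_N$ has no Lebesgue density point.

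Finally, the interval between two real points as in the statement lies in $X_N$. Its images stay in a compact subset of $V$, because real points near $\pi/2$ map into $V^N$. So its hyperbolic length in the piece of depth $n$ is bounded in $n$, and it is a point. ∎

**Lemma 3.4 (spreading).** *There is a $K_N$-qc map $H$ of $\mathbb C$ with $H(v)=\tilde v$ that equals $H_N$ outside the pieces of depth $N$ and satisfies $\tilde F\circ H=H\circ F$ outside $V^N$. In particular $K_n\le K_N$ for $n\le N$.*

*Proof.* Let $\psi$ realize $K_N$. Start with $H_N$, and alternately insert $\psi$ on $V^N$ and lift. The resulting maps are uniformly qc. Outside $X_N$ the sequence is eventually constant at each point, and there the limit has dilatation at most $K_N$ almost everywhere. Lemma 3.3 finishes the proof. ∎

We call $H$ a *pseudo-conjugacy of level $N$*. It can be adjusted to match further orbit points:

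**(M)** If $N=n+p$ is a child of $n$ and $0<i<p$, we may replace $H$ on the piece $F^i(V^N)$ by $\tilde F^i\circ H\circ(F^i|_{V^N})^{-1}$. The new map is $K_N$-qc and sends $v_i$ to $\tilde v_i$.

## 4. Proposition 3.2 implies the theorems

**Step 1.** *There is an odd quasisymmetric homeomorphism $h$ of $\mathbb R$, equal to the identity near $\infty$, with $h(f^n(t))=\tilde f^n(\tilde t)$ for all $n$.*

If the orbit lands on $0$, it is finite and its order is determined by $\kappa$, so the claim is clear. Otherwise we first find a qc map $H$, equal to $H_0$ outside $V$, with $H(v_i)=\tilde v_i$ for all $i$.

If $w$ is not recurrent, take a pseudo-conjugacy of level $N>\sup_{r\geq 1} m(r)$. For $i\ge1$, the points $v_i$ and $H^{-1}(\tilde v_i)$ coincide by Lemma 3.3.

If $w$ is recurrent, its shifts are distinct. Given $i_0$ and large $N$, the least period of $w[0,N)$ exceeds $i_0$, and the pieces $F^i(V^N)$, $i\le i_0$, are disjoint. Apply (M) for $0<i\le i_0$. Then let $i_0\to\infty$, using Proposition 3.2.

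In both cases, replace $H$ on each $U_j$ by the lift of $H|_V$. Restrict to $[0,\infty)$ and extend to an odd map.

**Step 2.** *There is an odd qc map $\Phi_0$ of $\mathbb C$ with $\Phi_0(T_t^n(t))=T_{\tilde t}^n(\tilde t)$ for all $n$.*

Extend $h$ to an odd qc map and lift it by $T_t$ and $T_{\tilde t}$. On the imaginary axis the lift is $iy\mapsto ih_1(y)$, where
$$h_1(y)=\operatorname{artanh}\big(h(t\tanh y)/\tilde t\,\big).$$
So $h_1$ is quasisymmetric, and it matches the imaginary points of the singular orbits.

The ratio $h_1/h$ is bounded above and below. Near $0$ this follows from quasisymmetry. Near $\infty$ it follows from the Hölder continuity of $h$ at $t$ and of $h^{-1}$ at $\tilde t$. Hence $h$ and $h_1$ together give a quasisymmetric map of the boundary of the first quadrant. Extend it to the quadrant and reflect in the axes.

**Step 3.** *The maps $T_t$ and $T_{\tilde t}$ are qc conjugate.*

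Define $\Phi_{n+1}$ by $T_{\tilde t}\circ\Phi_{n+1}=\Phi_n\circ T_t$ and $\Phi_{n+1}(0)=0$. These lifts are odd and symmetric, commute with $z\mapsto z+\pi$, and have the dilatation of $\Phi_0$. They match the singular orbits because the kneading sequences agree.

Working in each quadrant, we see that $\Phi_0$ and $\Phi_1$ are isotopic relative to $0$, $\infty$ and the singular orbits. Hence $\Phi_{n+1}=\Phi_n$ on $T_t^{-n}(0)$. The union of these sets is dense, so $\Phi_n$ converges to an odd qc conjugacy $\Phi$.

**Step 4: proof of Theorem A.** Suppose $t\ne\tilde t$, and let $\mu_\Phi$ be the Beltrami coefficient of $\Phi$. It is even, $\pi$-periodic and $T_t$-invariant. For complex $s$ with $|s|<1/\|\mu_\Phi\|_\infty$, let $\Phi^s$ have coefficient $s\mu_\Phi$ and fix $0,\pi,\infty$.

The conjugate of $T_t$ by $\Phi^s$ is an odd universal covering of $\widehat{\mathbb C}\setminus\{\pm\Phi^s(t)\}$ with deck group $\pi\mathbb Z$, and it fixes $0$. By continuity in $s$ it equals $T_{\Phi^s(t)}$. The holomorphic function $s\mapsto\Phi^s(t)$ takes both values $t$ and $\tilde t$, so it is open. Thus no parameter near $t$ is a virtual centre, and $\kappa$ is constant near $t$.

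So if the set of parameters with kneading sequence $\kappa(t)$ has two points, it is open. It is also bounded, and it is closed by Lemma 2.1(a). This is impossible. ∎

**Proof of Theorem B.** Openness is clear. Parameters in $(0,1)\cup(1,\pi/2)$ are hyperbolic [CJK1, §3]. Suppose an open interval in $(\pi/2,\infty)$ contains no hyperbolic parameter. By Lemma 2.1(a) it contains no virtual centre, so $\kappa$ is constant on it. By Theorem A this sequence is periodic. Then every parameter in the interval is parabolic by Lemma 2.1(b), contradicting Lemma 2.1(c). ∎

## 5. Chains of universal coverings

This section is independent of the dynamics. Let $\mathbb S=\{|\operatorname{Im}z|<\pi/2\}$, with its hyperbolic metric, which restricts to $|dx|$ on $\mathbb R$. Write $\mathcal N_r$ for hyperbolic $r$-neighbourhoods. The Green function with pole at $0$ is $\mathcal G(z)=-\log|\tanh(z/2)|$.

Define the universal covering $\Pi:\mathbb S\to\mathbb S\setminus\{0\}$ by $\tanh(\Pi(z)/2)=\exp(-e^{-z})$. It maps $\mathbb R$ onto $(0,\infty)$, with inverse
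$$x\mapsto-\log\mathcal G(x)=x-\log2-\omega(x).$$
The function $\omega$ is positive and decreasing, and
$$\omega(x)=\log(1+\mathcal G(x))+O(1),\qquad \omega(x)+|\omega'(x)|\le Ce^{-2x}\ \ (x\ge1).$$
By Hersch–Pfluger, a $K$-qc homeomorphism $\psi$ of $\mathbb S$ fixing $0$ satisfies
$$|\omega(\psi(x))-\omega(x)|\le\log K+C. \tag{5.1}$$

A *chain* is a sequence of maps $\Pi_l(z)=\Pi(\epsilon_lz+a_l)$, $0\le l<k$, with $\epsilon_l=\pm1$ and $a_l\in\mathbb R$. We regard $\Pi_l$ as mapping level $l+1$ to level $l$. The *marked points* at level $l$ are
$$x_l^l=0,\qquad x_l^j=\Pi_l\circ\dots\circ\Pi_{j-1}(0)>0\quad(l<j\le k).$$
Their order depends only on the signs $\epsilon_l$.

**Proposition 5.1.** *Given $C_0\ge1$ and $\theta\in(0,1)$, there are $A_0$ and $C$ with the following property. Suppose that two chains have the same signs and that both satisfy*
$$x_0^j\le C_0,\qquad\Big|\frac1{1+x_l^j}-\frac1{1+x_l^k}\Big|\le C_0\theta^{j-l}. \tag{5.2}$$
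*Suppose also that, for some $A\ge A_0$,*
$$|\omega(x_l^j)-\omega(\tilde x_l^j)|\le A\qquad(l<j\le k). \tag{5.3}$$
*Let $\psi$ be a $C_0$-qc homeomorphism of $\mathbb S$ fixing $0$. Then there are qc homeomorphisms $\psi_0,\dots,\psi_k$ of $\mathbb S$ fixing $0$, of dilatation at most $\exp(C\log^2A)$, such that outside compact sets $\psi_0=\psi$ and $\psi_{l+1}$ is the symmetric lift $\Pi_l^{-1}\circ\psi_l\circ\tilde\Pi_l$.*

At each level we must correct the lift so that it fixes $0$. Each correction costs a factor $A^C$ in dilatation. We arrange that only $O(\log A)$ corrections affect any one point.

*Proof.* Let $A$ be large. Put $B=A^6$, and let $g$ be the least integer with $C_0\theta^g\le B^{-4}$, so that $g\asymp\log A$. Put $\delta=10^{-4}/g$ and $z_l=x_l^k$.

### Step 1: the positions of the marked points

By (5.2), for $j\ge l+g$,
$$z_l\le2B\ \Rightarrow\ |x_l^j-z_l|\le1/B,\qquad z_l>B\ \Rightarrow\ x_l^j\ge B/2. \tag{5.4}$$
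The same holds for the second chain.

We claim that if $z_m>B$ for $l\le m<l'$, then $l'-l\le C\log z_l$. By (5.2) there is $i=O(\log z_l)$ with $|x_l^{l+i}-z_l|\le\theta^{i/2}$, unless $l+i>k$, in which case there is nothing to prove. While $z_m>B$, each lift multiplies this distance by at most $\theta^{-1/2}$. So $l'>l+i$ would give $z_{l+i}\le1$, a contradiction.

Define *reset levels* as follows: $l_0=0$, and $l_{s+1}$ is the least $l\ge l_s+2g$ with $z_l\le B$. The levels from one reset up to, but excluding, the next form an *epoch*. The last epoch ends at $k$. An index $j\ge l$ is *near* at level $l$ if $x_l^j<B/2$. From (5.2), (5.4) and the claim we obtain, in each epoch and for each fixed $j$:
$$j\text{ is near at no more than }3g\text{ levels},\qquad\sum_le^{-x_l^j}\le\sum_l\frac1{1+x_l^j}\le Cg. \tag{5.5}$$

We next prove, by induction on $l$, that
$$|x_l^j-\tilde x_l^j|\le A^2. \tag{5.6}$$
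Put $u_m^j=x_m^j-\tilde x_m^j$. Up to a sign and an additive constant common to all $j$, passing to level $m+1$ changes $u_m^j$ by $\omega(\tilde x_m^j)-\omega(x_m^j)$. The size of this change is at most $A$. By induction it is at most $Ce^{-x_m^j}$ if $j$ is not near.

Let $m$ be the last reset level not exceeding $l-g$, or $m=0$ if $l<g$. Then $|u_m^j-u_m^l|\le C$, by (5.4) or (5.2). At most two epochs lie between $m$ and $l$. So (5.5) gives $|u_l^j|=|u_l^j-u_l^l|\le CgA\le A^2$.

### Step 2: moves and the state after a reset

Let $h$ be an increasing piecewise linear homeomorphism of $\mathbb R$ that is the identity outside an interval $I$. Assume that $|I|\le A^C$ and that the slopes lie in $[A^{-C},A^C]$. For $\delta\le\eta\le1/20$, linear interpolation extends $h$ to an $A^{C'}$-qc map. This map equals $h(x)+iy$ for $|y|\le\eta$ and is the identity outside $I\times[-2\eta,2\eta]$. We call it a *move*, and take $\eta=\delta$ unless stated otherwise.

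At each level we start with the lift of the preceding map, or with $\psi$ at level $0$. At a reset level we first perform a *reset*. At every level we then perform a *push*, which produces $\psi_l$.

We drop the level from the notation, and write $y^j$ for the image of $\tilde x^j$ under the current map. The points $y^j$ have the same order as the points $x^j$. We regard the dilatation of the current map as a function on its target.

For an interval $Z$, let $Z^{(r)}$ be its $r$-neighbourhood in $\mathbb R$. A reset at level $l$ will produce the following state.

**(R1)** There are intervals $Z\ni z_l$ and $\tilde Z\ni\tilde z_l$, of length at most $A^3/4$. The current map sends $\tilde\Omega=\tilde Z^{(2)}\times(-\frac1{20},\frac1{20})$ onto $\Omega=Z^{(2)}\times(-\frac1{20},\frac1{20})$, with dilatation at most $A^C$ there.

**(R2)** Each index is either *inner*, with $x^j,y^j\in Z^{(1)}$, or *outer*, with $[x^j,y^j]$ disjoint from $Z^{(3)}$. All $j\ge l+g$ are inner, and $|y^j-x^j|\le10A^3$ for all $j$.

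We call $\Omega$, and its full preimage at each later level, the *zone* of this reset. The same term is used for $\tilde\Omega$.

### Step 3: the pushes during an epoch

We maintain a partition of the indices into *cells*. The *hull* of a cell is the convex hull of its points $x^j$ and $y^j$. Its *spread* is the diameter of $\{0\}\cup\{y^j-x^j\}$.

We start with three cells: the inner indices, and the outer indices on each side. Before each push, we split every cell at all gaps of length at least $1$ in the union of its segments $[x^j,y^j]$. Cells are never merged during an epoch. We verify inductively that all spreads are at most $A^4$ and all dilatations are at most $e^A$.

Suppose $j$ is not near. By (5.2), all but $O(\log x^j)$ of the marked points in $[0,x^j]$ lie in one interval of length $1$. Consecutive marked points of a cell differ by at most $3A^4$. Since $x^j\ge A^6/2$, it follows that
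$$\text{the hull of the cell of }j\text{ lies in }[x^j/2,\infty). \tag{5.7}$$

At level $l$, call the cell containing the index $l$ *active*. By (5.7) all its indices are near, so its hull $I$ has length at most $B$. Let $\pi_I$ be the nearest-point projection of $\mathbb R$ onto $I$, and put $\eta_0=\delta/(4B)$. On $I$ define
$$h(y)=(1-\eta_0)\,\pi_I(y-y^l)+\eta_0\,(y-y^l).$$
Extend $h$ piecewise linearly so that it is the identity outside $I^{(\delta)}$. The push is post-composition with the corresponding move.

Since $h(y^l)=0$, the new map fixes $0$. The hull stays in $I^{(\delta)}$. Up to an error $\delta$, the new value of $y^j-x^j$ lies between $0$ and the old value of $(y^j-x^j)-(y^l-x^l)$. So the spread grows by at most $2\delta$.

If a cell and its ancestors have been active $a$ times in this epoch, attach to it the neighbourhood $\mathcal N_{1/100-2a\delta}$ of its hull. By (5.5), $a\le3g$. These neighbourhoods are initially disjoint. They remain disjoint, and nested in those of their ancestors, under splitting and pushing. By the Schwarz lemma the same holds under lifting. Each push is supported in the neighbourhood of the active cell. We conclude:

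* A push does not affect the other cells.
* Pushes of inner cells are supported inside the zone, and pushes of outer cells outside it. So the map continues to send zone onto zone.
* The pushes of one epoch multiply the dilatation bound by at most $A^{Cg}$.

In particular, the dilatation on the current zone is at most $M=A^{Cg}$.

After the push, discard the index $l$ and lift. Up to a common sign, $y^j-x^j$ changes by $\omega(x^j)-\omega(y^j)$. By (5.1) and (5.3), this has size at most $2A+C$. If the cell contains an index $i$ that is not near, then by (5.7) all these changes in the cell are $O(e^{-x^i})$.

Following the cell of a fixed index, (5.5) shows that its spread grows by at most $CgA$ during the epoch. So inner cells have spread at most $A^3$, and all cells have spread at most $A^4$.

### Step 4: there is room for the next reset

Let $l<l'$ be consecutive reset levels. Let $S_m$ be the convex hull of the points $x_m^j$, $j\ge m$. All indices surviving at level $l'$ were inner at level $l$. Their points $x^j,y^j$ project into $Z^{(1+3g\delta)}$ at level $l$. So the $\frac1{100}$-neighbourhood of the convex hull of these points lies in the zone.

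We claim that $\mathcal N_{10}(S_{l'})$ also lies in the zone. By (5.4), for $l+g\le m\le l'$ the interval $S_m$ projects to within $1/B$ of $z_l$. There are two cases.

* Some such $S_m$ has length at least $1$. By normal families, $\mathcal N_{10}(S_m)$ projects into $\mathcal N_{1/50}(z_l)$ when $B$ is large. The Schwarz lemma gives the claim.
* All these $S_m$ have length less than $1$. The hyperbolic derivative of $\Pi$ is at most $1-c$ on $\Pi^{-1}(\mathcal N_{11}(0))$. So $\mathcal N_{10}(S_{l'})$ projects into $\mathcal N_{10(1-c)^g}(S_{l+g})$, and the claim follows again.

By (5.6), $\tilde z_l\le2B$, so the same claim holds for the second chain.

### Step 5: the reset

Let $l$ be a reset level, and write $z=z_l$, $\tilde z=\tilde z_l$. For $l=0$, take the preceding zones to be $\mathbb S$.

Link two indices that are adjacent in the order of the marked points if their distance is less than $5$ in at least one chain. Declare the linked class of $k$ to be inner. Let $Z$ and $\tilde Z$ be the convex hulls of its marked points. By (5.4), this class contains all $j\ge l+g$. By (5.6), both hulls have length $O(gA^2)$. The other marked points are at distance at least $5$ from these hulls.

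We make three modifications. By Step 4, all are supported in the preceding zones.

*(i) Match the last marked point.* Post-compose with a move, supported close to $[y^k,z]$, that takes $y^k$ to $z$. The new map $\phi$ sends $\tilde z$ to $z$. Its dilatation on the zone is at most $M'=MA^C$.

*(ii) Make the map a translation near $\tilde z$.* Let $\chi$ be the self-map of the Euclidean disc $D(z,\frac12)$ that fixes $z$, has the Beltrami coefficient of $\phi^{-1}$ on $D(z,\frac14)$, and is conformal elsewhere.

The set $\chi(D(z,\frac14))$ lies in a fixed smaller concentric disc $D'$. By reflection, the boundary values of $\chi$ lie in a compact family of analytic diffeomorphisms. So they have a $C$-qc extension $\chi_1$ that is the identity on $D'$. Post-compose $\phi$ with $\chi_1^{-1}\circ\chi$, extended by the identity.

By Hersch–Pfluger, the new map and its inverse are conformal on discs of radius $e^{-CM'}$ about $\tilde z$ and $z$. By Koebe's theorem, a correction of bounded dilatation makes the map affine on a disc of radius $e^{-C'M'}$, with slope $e^{O(M')}$. Now compose on both sides with radial stretches of dilatation $O(M')$, supported in the discs of radius $\frac12$. We obtain a map that is a translation on $D(\tilde z,\frac1{10})$.

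*(iii) Inflate.* Let $\beta$ be a move with $\eta=\frac1{20}$, supported over $Z^{(4)}$, that sends $[z-\frac r{60},z+\frac r{60}]$ onto $Z^{(r)}$ for $r=1,2,3$. Define $\tilde\beta$ in the same way. Post-compose with $\beta$ and pre-compose with $\tilde\beta^{-1}$.

On $\tilde\Omega$, the resulting map is a composition of two moves and a translation. This gives (R1). It maps $\tilde Z^{(r)}$ onto $Z^{(r)}$ for $r=1,2,3$. Outer points $\tilde x^j$ lie outside the supports of the pre-compositions. The post-compositions displace any point by at most $9A^3$ in total. This gives (R2).

By Step 4, the neighbourhoods attached to all the new cells lie in the preceding zone.

### Conclusion

A reset and the pushes of its epoch change the map only in the preceding zone. There the dilatation was at most $M$, and it becomes at most $M^C$. Elsewhere it is inherited by lifting. By induction, it is everywhere at most $M^C\le\exp(C'\log^2A)$. For large $A$ this is less than $e^A$, which closes the induction. ∎

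## 6. Choosing a chain of pieces

From now on $w$ is recurrent. For $n\ge1$, let $q(n)$ be the least $r\ge1$ with $m(r)\ge n$. The first child of $n$ is $n^+=n+q(n)$.

**Lemma 6.1.** *Let $q=q(n)$, $\mu=m(q)$, $E=q+\mu$ and $u=w[0,q)$. Thus $w$ agrees with $u^\infty$ for exactly $E$ symbols.*

(a) *If $n\le n'\le a\le E$, then $n'+q(a)$ is a child of $n'$.*

(b) *We have $q(\mu+1)>\mu$. In particular, $n$ has a child $n+p$ with $p>n$.*

(c) *If $\mu\ge q$, no shift of $w$ agrees with $u^\infty$ for more than $E$ symbols.*

*Proof.* If $m(d)\ge n$ and $d+n\le E$, then $q$ divides $d$, since otherwise $d\bmod q$ would be an earlier return. The minimality of $q$ also shows that $u$ is not a proper power.

(a) Put $r=q(a)$. Suppose $0<s<r$ and $s+m(s)\ge n'+r$. Then $d=r-s$ satisfies $m(d)\ge n'$ and $d+n'\le m(s)<a$. So $q$ divides $d$, and $w[s,r+a)$ is a prefix of $u^\infty$. This gives $m(s)\ge a$, a contradiction.

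(b) Suppose $r=q(\mu+1)\le\mu$. Then $u$ occurs at position $r$ inside $w[0,E)$. Hence $q$ divides $r$, and $m(r)=E-r\le\mu$, a contradiction.

(c) The map $F^q$ is monotone on $V^q\cap\mathbb R$, which contains $v$ and $v_q$. If it were decreasing, it would map $[v_q,v]$ into itself, contrary to (P). So it is increasing.

Write $E=iq+b$ with $0\le b<q$. If the itinerary of $v_r$ agreed with $u^\infty$ for $E+1$ symbols, we would have $v_{r+iq}\le v_{iq}\le v$ and $v_{r+iq}\in V^{b+1}$. Then $v_{iq}\in V^{b+1}$, contrary to the definition of $E$. ∎

**Lemma 6.2.** *Let $N=n+p$ be the last child of $n$. If $r\ge0$ and $v_r\in V^N$, then $v_{r+p}\in V^{n^+}$.*

*Proof.* Suppose not. Let $r+p+d$ be the first time after $r+p$ at which the orbit is in $V^n$. Then $w[r+p,r+p+d+n)$ is not a prefix of $w$. Replace $r$ by the first position at which the word $w[r,r+p+d+n)$ occurs, and put $N'=r+p+d+n$.

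Suppose $0<s<r+p+d$ and $s+m(s)\ge N'$. Each possible position of $s$ gives a contradiction:

* If $s\le r$, the word also occurs at $r-s$.
* If $r<s<r+p$, then $s-r$ is a period of $w[0,N)$ smaller than $p$.
* If $s=r+p$, then $w[r+p,N')$ is a prefix of $w$.
* If $s>r+p$, the choice of $d$ is violated.

So $N'>N$ is a child of $n$, a contradiction. ∎

**In the rest of this section, assume that every $n\ge1$ has finitely many children.** Let $S(n)$ be the convex hull of the points $v_r$, $r\ge0$, that lie in $V^n$.

**Lemma 6.3.** *Every $n$ has two descendants $N_1,N_2$ such that the subintervals $F^{N_i-n}(S(N_i))$ of $S(n)$ are disjoint, and the same holds for $\tilde F$. Each $N_i$ is reached in at most four generations, the final step being to a last child.*

*Proof.* We use the notation of Lemma 6.1. The argument is combinatorial, so it applies to both maps.

*Case $\mu<n+q$.* Let $r_1=q<r_2$ be the first two return times to $V^n$, and put $b_i=n+r_i$. These are descendants of generation at most two. Let $N_i$ be the last child of $b_i$.

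Put $Q=q(b_1)$. The case assumption gives $Q\ge r_2$. By Lemma 6.2, $F^{N_i-n}(S(N_i))\subset Y^{n+Q}(v_{r_i})$. If these two pieces were equal, the occurrence of $w[0,b_1)$ at position $Q$ would give another at position $Q-(r_2-r_1)>0$. This contradicts the definition of $Q$.

*Case $\mu\ge n+q$.* Put $b_i=n+iq$ for $i=1,2$, and $r=q(E)>\mu$. Then $b_i$ has generation $i$. By Lemma 6.1(a), $b_i+r$ is a child of $b_i$. Let $N_i$ be the last child of $b_i+r$.

Since $b_i+r>E$, we have $q(b_i+r)\ge r$. So Lemma 6.2 gives $F^{N_i-b_i}(S(N_i))\subset Y^{E+1}(v_r)$. By Lemma 6.1(c), the points of $F^{N_i-n}(S(N_i))$ follow $u^\infty$ for exactly $E-iq$ symbols. Hence the two intervals are disjoint. ∎

Put $J_n=V^{n^+}\cap(0,v]$, and let $D_n$ be its hyperbolic length in $V^n$. This length is finite for every $n\ge1$, whatever the number of children. Otherwise $J_n=V^n\cap(0,v]$ would be mapped into itself by $F^{q(n)}$, contrary to (P).

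Identify $(V^n,v)$ conformally with $(\mathbb S,0)$, so that real points to the left of $v$ become positive. A sequence $n_0,\dots,n_k$, each a child of the preceding one, then defines a chain. Its marked point $x_l^j$ is the position of $v_{n_j-n_l}$ in $V^{n_l}$. The signs are the same for $F$ and $\tilde F$.

**Lemma 6.4.** *There are constants $C_0,\theta$ and an infinite sequence $n_0<n_1<\cdots$ of successive children with the following properties.*

* *The depth $n_1$ is the last child of $n_0$, and among any four consecutive steps one is to a last child.*
* *For every $k\ge1$ and every child $N$ of $n_k$, the sequence $n_0,\dots,n_k,N$ satisfies (5.2) for both maps.*

*Proof.* Let $n_0=1$, and let $n_1$ be its last child. Lemma 6.2 gives $x_0^j\le D_{n_0}$.

For an interval $I\subset S(n_k)$ and $l\le k$, let $\nu_l(I)$ be the measure of its image at level $l$ with respect to $dx/(1+x)^2$ on $[0,\infty)$. Put $\theta=(2/3)^{1/4}$ and
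$$\Theta_k=\sum_{l\le k}\theta^{l-k}\big(\nu_l(S(n_k))+\tilde\nu_l(\tilde S(n_k))\big).$$
One of the two choices in Lemma 6.3 accounts for at most half of this sum. Extend the sequence by that choice, up to an index $k'\le k+4$. Then $\Theta_{k'}\le\frac34\Theta_k+12$.

Repeating this keeps $\Theta$ bounded. So $\nu_l(S(n_j))\le C\theta^{j-l}$ for all $l\le j$, and likewise for $\tilde F$. The image of $S(n_j)$ at level $l$ contains $x_l^j$ and all later marked points, including that of $N$. This gives (5.2). ∎

## 7. Real estimates

This section does not assume that the number of children is finite. Define the *height* of $x\in(-t,t)$ by
$$\tau(x)=\log\frac{t+|x|}{t-|x|}.$$
The *length* of $[a,b]$ in $(a',b')$ is $\log\frac{(b-a')(b'-a)}{(a-a')(b'-b)}$. It increases when the ambient interval shrinks and when a continuous iterate of $f$ is applied. For intervals in $(0,t)$, length in $(-t,t)$ is the difference of heights.

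We have $\tau(f(x))=2t|\tan x|$. So $f(x)$ has height $\alpha$ exactly when $x$ is at distance $\eta(\alpha)=\arctan(2t/\alpha)$ from the nearest pole.

Let $r_n$ be the conformal radius of $V^n$ at $v$, and put $\rho_n=1+\log(r_0/r_n)$. This increases to infinity, by Lemma 3.3. Let $\mathcal G_n$ be the Green function of $V^n$ with pole at $v$. For $x\in(\pi/2,v)$, Koebe's theorem gives
$$\mathcal G_n(x)=\max(\tau(x)-\rho_n,0)+O(1),\qquad\tau(x)\ge\rho_n-2\operatorname{dist}_{V^n}(x,v)-C\qquad(x\in V^n), \tag{7.1}$$
$$\tau(x)\le\rho_n+C\qquad(x\notin V^n). \tag{7.2}$$

We also have
$$\tau(v_r)\le C\rho_r\qquad(r\ge1). \tag{7.3}$$
To see this, apply Harnack's inequality to $\mathcal G_0\circ F^r$ on $V^r$. If (7.3) failed for a large $C$, then $F^r$ would map the disc $D(v,r_r/10)\subset V^r$ into itself, contrary to (P).

Finally, $\rho_N=\max_{\partial V^N}\mathcal G_0+O(1)$. So Hersch–Pfluger shows that a pseudo-conjugacy $H$ of level $N$ satisfies
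$$\frac1{CK_N}\le\frac{\tilde\tau(H(x))}{\tau(x)},\ \frac{\tilde\rho_N}{\rho_N}\le CK_N\qquad(\pi/2<x<v). \tag{7.4}$$

The first estimate is a quantitative version of Guckenheimer's closest-return argument [G].

**Lemma 7.1.** *Let $f^n$, $n\geq 1$, be continuous on a compact interval $Y\subset(0,t)$. Suppose that the images $Y_i$ of $Y$ under $|f^i|$, $0\le i\le n$, are disjoint subintervals of $(0,t)$, with $Y_n$ the rightmost. If $\min_{Y_n}\tau\ge2\min_Y\tau$, then $\tau$ varies by at most $C$ on $Y$.*

*Proof.* Let $0=i_0<\dots<i_s=n$ be the times at which $Y_i$ lies to the right of all earlier images. Let $[\alpha_m,\beta_m]$ be the range of heights on $Y_{i_m}$, and put $\ell_m=\beta_m-\alpha_m$. We may assume that $\ell_0$ is large.

*Growth of the lengths.* Fix $m<s$, and put $J=(\min Y_{i_m},t)$. Pull back the appropriate one of $\pm J$ along the orbit of $Y$, from time $i_{m+1}$ to time $i_m$. All the pullbacks lie in $(-t,t)$. Indeed, one containing $t$ or $-t$ would contain the corresponding interval $\pm\overline J$, contrary to (P).

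So a subinterval of $(-t,t)$ containing $f^{i_m}(Y)$ is mapped, at time $i_{m+1}-1$, onto a one-sided neighbourhood of a pole of size $\eta(\alpha_m)$. Compare lengths, using $\cot a-\cot b=\frac{\sin(b-a)}{\sin a\sin b}$ and $\frac2\pi x\le\sin x\le x$ on $[0,\frac\pi2]$. This gives
$$\ell_m\le1+\log\Big(1+\frac{\ell_{m+1}}{\alpha_{m+1}-\alpha_m}\Big).$$
Since $\ell_0$ is large, induction gives $\ell_{m+1}\ge2(\alpha_{m+1}-\alpha_m)\ge2\ell_m$. So successive differences of the $\alpha_m$ at least double. With $L=\alpha_s$ we get $L-\alpha_{s-1}\ge\frac12(L-\alpha_0)\ge L/4$. It remains to bound $\ell_{s-1}$.

*The last step.* The interval $f^{n-1}(Y)$ lies within $\eta(L)$ of a pole $c_0$. On the same side of $c_0$, the pullback to time $i_{s-1}$ is defined up to distance $\eta(3L/4)\ge\frac54\eta(L)$.

Extend it on the other side of $c_0$, by the largest distance $\eta(L')\le\eta(L)$ for which all pullbacks stay in $(-t,t)$. We claim that $L'\le2L$. Given this, $f^{n-1}(Y)$ has bounded length in the extended interval, so $\ell_0\le\ell_{s-1}\le C$.

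Suppose $L'>L$. At some time $i$, the pullback of the extension ends at $t$ or $-t$. By symmetry assume it is $t$. Let $\gamma$ be the pullback of $c_0$ at that time, so that $f^i(Y)<\gamma<t$.

The map $f^{n-i}$ is continuous on $(\gamma,t]$, and its image consists of negative points of height at least $L'$. By (P), $\gamma>0$ and $\tau(\gamma)\ge L'$. For $y\in f^i(Y)$, the length of $[y,\gamma]$ in $(-t,t)$ is therefore at least $L'-L$. The length of its image in the extended interval is at most $C+\log(L'/L)$. Since $L$ is large, $L'\le2L$. ∎

**Corollary 7.2.** *Let $H$ be a pseudo-conjugacy of level $N\ge1$, and put $\hat v_i=H^{-1}(\tilde v_i)$. Suppose that $\tau(v_r),\tau(\hat v_r)\ge L$ whenever $r\ge1$ and $v_r\in V^N$. Then for every $i\ge1$, either $|\tau(v_i)-\tau(\hat v_i)|\le C$, or both heights are at least $L/2$.*

*Proof.* Assume $v_i\notin V^N$, and let $r>i$ be the next time the orbit is in $V^N$. For each $j$, the points $v_j$ and $\hat v_j$ lie in the same piece of depth $N$. Also $F(\hat v_j)=\hat v_{j+1}$ for $i\le j<r$.

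So all points of the interval $Y$ between $v_i$ and $\hat v_i$ first enter $V^N$ at the same time, and they arrive between $v_r$ and $\hat v_r$. Up to that time the images of $Y$ under the iterates of $|f|$ are disjoint, since they have different entry times. Apply Lemma 7.1. ∎

**Lemma 7.3.** *Let $N=n+p$ be a child of $n$ with $m(p)\ge n^+$. Every real point $x<v$ of $V^{n^++p}$ satisfies*
$$\tau(x)\ge\rho_N-C(1+D_n+\log\rho_N).$$

*Proof.* We have $F^p(x)\in J_n$, and $\mathcal G_n\ge e^{-D_n}$ on $J_n$. Moreover
$$\operatorname{dist}_{V^N}(x,v)=\big|\log\big(\mathcal G_n(F^px)/\mathcal G_n(v_p)\big)\big|.$$
So (7.1) and (7.3) give the estimate whenever $\tau(F^px)\le\tau(v_p)+1$. If $F^p$ is increasing, this covers every $x$.

Otherwise $F^p=-f^{a+1}$ for some $a$, and the left endpoint $\gamma$ of $V^N\cap\mathbb R$ is mapped by $f^a$ to a pole $c_0$. Choose $x_0\in(\gamma,v)$ with $\tau(F^px_0)=\tau(v_p)+1$.

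Extend the inverse branch of $f^a$ to the left of $c_0$ until some pullback reaches $-t$. The extension ends at a point $-f^i(t)$ with $i\le a$. By (7.3), this point is at distance at least $c/\rho_N$ from $c_0$. Also $f^a(v)-f^a(x_0)\ge c/\rho_N^2$. Comparing lengths gives $\tau(x_0)-\tau(\gamma)\le C(1+\log\rho_N)$. So the estimate for $x_0$ implies it for all $x\in(\gamma,x_0)$. ∎

## 8. Proof of Proposition 3.2

Since $K_N$ is non-decreasing, it suffices to bound it along a sequence tending to infinity.

### Case 1: some $n\ge1$ has infinitely many children

Constants may depend on this fixed $n$. Suppose $n+p$ is a child with $m(p)<n^+$, and let $p'$ be the next return time to $V^n$. Then $n+p'$ is also a child, since $p+m(p)<n+p'$. By recurrence, infinitely many children $n+p$ therefore have $m(p)\ge n^+$.

Let $b\in\{n,n^+\}$, and let $b+p$ be a child of $b$ with $m(p)\ge b^+$. The lift of $H_b$ to $V^{b+p}$ sends $v$ to a real point at hyperbolic distance
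$$\Delta=\big|\log\big(\tilde{\mathcal G}_b(H_bv_p)/\tilde{\mathcal G}_b(\tilde v_p)\big)\big|$$
from $\tilde v$. A shear of $\mathbb S$, equal to the identity on the boundary, corrects this with dilatation $O(1+\Delta^2)$. Since $\mathcal G_b\asymp\tau$ on $J_b\setminus\{v\}$,
$$K_{b+p}\le C\Big(1+\Big|\log\frac{\tau(v_p)}{\tilde\tau(\tilde v_p)}\Big|\Big)^2. \tag{8.1}$$

If $m(p)$ is bounded along infinitely many of our children, both heights are bounded by (7.2), and we are done.

Otherwise $m(p)\to\infty$. For large $p$, the depth $N=n^++p$ is a child of $n^+$, and (8.1) applies to it. By Lemma 7.3, Corollary 7.2 applies at level $N$ with $L=\rho_{n+p}/2$. By (7.3), $L\ge c\,\tau(v_p)$. Either alternative of the corollary, together with (7.4), gives
$$\tau(v_p)\le C\tau(\hat v_p)\le CK_N\,\tilde\tau(\tilde v_p).$$
The same holds with the two maps interchanged. So (8.1) gives $K_N\le C(1+\log K_N)^2$, and $K_N$ is bounded.

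### Case 2: every $n\ge1$ has finitely many children

Take the sequence of Lemma 6.4. Let $A_k$ be the least $A\ge A_0$ for which $n_0,\dots,n_k$ satisfies (5.3). Apply Proposition 5.1 to $H_{n_0}^{-1}$ in the strip coordinates. The resulting $\psi_k$ has the boundary values of $H_{n_k}^{-1}$, so
$$\log K_{n_k}\le C\log^2A_k. \tag{8.2}$$
If $A_k$ is bounded, we are done. Assume that it increases to infinity.

**The pieces shrink very fast.** One of the four steps after $n_k$ goes to a last child. By Lemma 6.1(b), its return time exceeds $n_k$. So by (M), any one marked point of the chain $n_0,\dots,n_k$ can be matched, together with $v$, by a $K_{n_{k+4}}$-qc map of the relevant piece. Now (5.1) and (8.2) give
$$A_k\le\log K_{n_{k+4}}+C\le C\log^2A_{k+4}.$$
Hence $A_k$ grows faster than every exponential.

Put $\hat\rho_n=\rho_n+\tilde\rho_n$. By (7.1) and (7.3), $A_k\le\log\hat\rho_{n_k}+C$. So there are infinitely many $k$ with
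$$\hat\rho_{n_{k+1}}\ge\hat\rho_{n_k}^{\,2},\qquad k\le\log\hat\rho_{n_k}. \tag{8.3}$$
Fix a large such $k$. Put $n=n_k$, let $N$ be the last child of $n$, and write $\rho=\hat\rho_N$ and $K=K_N$. Then $\hat\rho_n\le\sqrt\rho$.

Let $A\ge A_0$ be the least constant in (5.3) for the chain $n_0,\dots,n_k,N$. As before,
$$\log K\le C\log^2A,\qquad A\le\log\rho+C. \tag{8.4}$$
In particular $K=\rho^{o(1)}$.

**A bound for $D_n$.** The image of $V^{n^+}$ under $F^{n-n_0}$ lies in a piece of depth at least $n_0^+$. By Lemma 6.2 that piece meets $V^{n_0^+}$, so it lies in $V^{n_0^+}$. Thus the image of $J_n$ at level $0$ has length at most $D_{n_0}$.

The left endpoint of $J_n$ is on the boundary of a first return domain of $V^n$, so its first $n$ images avoid $V^n$. By (7.2) and (7.3), the images of both endpoints at the levels $l<k$ have height $O(\rho_n)$. By the formula for $\Pi^{-1}$ in §5, each lift therefore adds at most $\log\rho_n+C$ to the length. With (8.3), we get $D_n,\tilde D_n\le C\log^2\rho$.

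**Closing the estimate.** By (7.4), $\rho_N$ and $\tilde\rho_N$ are at least $\rho/(CK)$. By Lemmas 6.2 and 7.3, every $r\ge1$ with $v_r\in V^N$ satisfies $\tau(v_r)\ge\rho_N/2$ and $\tilde\tau(\tilde v_r)\ge\tilde\rho_N/2$. Using (7.4) again, Corollary 7.2 applies at level $N$ with
$$L=\rho/(CK^2)=\rho^{1-o(1)}.$$

Let $v_i\in V^{n_l}$, with $l\le k$ and $1\le i\le N$, be a marked point of the chain. The corollary gives two possibilities.

* The heights of $v_i$ and $\hat v_i$ differ by $O(1)$. By (7.1), so do their values of $\mathcal G_{n_l}$. By Hersch–Pfluger, $1+\mathcal G_{n_l}(v_i)$ and $1+\tilde{\mathcal G}_{n_l}(\tilde v_i)$ then differ by a factor of at most $CK$.
* Both heights are at least $L/2$. By (7.3) and (7.4), $\tau(v_i)$ and $\tilde\tau(\tilde v_i)$ then lie in $[\rho/(CK^3),C\rho]$. Since $\hat\rho_{n_l}\le\sqrt\rho$, (7.1) puts the two Green values in an interval of the same form.

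In both cases the difference in (5.3) is at most $3\log K+C$. So $A\le3\log K+C$, and (8.4) gives $A\le C\log^2A$. This bounds $A$, and hence $K_N$, independently of $k$.

This proves Proposition 3.2, and with it Theorems A and B. ∎
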